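\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sect}[1]{\bigskip\refstepcounter{section}\noindent{\bf \S\thesection. #1}\par\nobreak\smallskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\newenvironment{stmt}[1]{\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title{Stein's Weighted Extension Inequality Holds with H\"older Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\sect{Summary}

Consider a compact $C^2$ hypersurface $S\subset\R^n$, $n\ge2$, possibly with
boundary, and with no assumption on its curvature. Write $\sigma$ for surface
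measure, $N(\xi)$ for the line through $0$ normal to $S$ at $\xi$, and
$\widehat{g\,d\sigma}(p)=\int e^{ip\cdot\xi}g\,d\sigma$.

For $0\le\alpha<1$, call a Borel set $T\subset\R^n$ an \emph{$\alpha$-tube} in
the direction of a line $N$ if
\begin{equation}\label{tube}
\dist(p-p',N)\le(1+|p-p'|)^\alpha\qquad\text{for all }p,p'\in T.
\end{equation}
Such a set has bounded cross-sections, but over a length $r$ it may drift
sideways by $r^\alpha$. For a locally finite positive measure $w$ on $\R^n$, let
$w^*_\alpha(\xi)$ be the supremum of $w(T)$ over the $\alpha$-tubes in the
direction $N(\xi)$.\footnote{Compact tubes suffice, and the supremum over those
in a fixed ball is upper semicontinuous in the direction. So $w^*_\alpha$ is
Borel.} Our main result is the following.

\begin{stmt}{Theorem 1}
If $\alpha>\frac12$, then for all $w$ and all $g\in L^2(\sigma)$
\begin{equation}\label{main}
\int_{\R^n}|\widehat{g\,d\sigma}|^2\,dw\le
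C(S,\alpha)\int_S|g(\xi)|^2\,w^*_\alpha(\xi)\,d\sigma(\xi).
\end{equation}
\end{stmt}

The inequality is global and has no $R^\ve$ or logarithmic factor. The exponent
$\frac12$ cannot be lowered.

\begin{stmt}{Theorem 2}
Let $n\ge2$ and $0\le\alpha<\frac12$. There is a compact $C^2$ hypersurface
with positive definite second fundamental form for which \eqref{main} is false.
Moreover, for some $c>0$ and arbitrarily large $R$, it fails by a factor $R^c$
with $w$ supported in a slab of width $R$.
\end{stmt}

See \S2, \S3 for Theorem 1 and \S5 for Theorem 2.

Behind the work of Bourgain and Guth [BG], and much of restriction theory, is
the question of how far oscillatory integrals are governed by the geometry of
tubes. The strongest proposed answer goes back to Stein [St]. It is
\eqref{main} with $\alpha=0$, that is, with straight tubes. With $w^*_0$
replaced by its supremum, it is the Mizohata--Takeuchi conjecture (cf.\ [Mi]).
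The latter is true on the sphere for radial weights [BRV], [CS]. For general
weights in a ball of radius $R$ and strictly convex $S$, Carbery, Iliopoulou and
Wang [CIW] proved it with a loss $R^{\frac{n-1}{n+1}+\ve}$. Cairo [Ca] disproved
both conjectures by exhibiting a logarithmic loss, and Cairo and Zhang [CZ]
found convex $C^k$ hypersurfaces with a power loss.

Theorems 1 and 2 show what survives. The reduction to geometry is valid for every
weight and every $C^2$ hypersurface if the tubes are allowed to bend, and the
critical amount of bending is the square root of the length. To our knowledge,
no such replacement for Stein's inequality was known, even for the circle.

Theorem 1 follows from a more precise statement. Put $d=n-1$ and $p=(x,t)$. Let
$\phi\in C^1(\R^d)$ be real, with $\nabla\phi$ Lipschitz with constant
$\Lambda>0$, and set
$$
Ef(x,t)=(2\pi)^{-d/2}\int_{\R^d}e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\xi,\qquad
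v(\xi)=-\nabla\phi(\xi).
$$
This includes the elliptic and non-elliptic Schr\"odinger equations, without any
frequency cutoff. Let
$$
\omega(\tau)=\tau^{1/2}(10+|\log\tau|)^3 .
$$
Given $A>0$, denote by $\Gamma(\xi)$ the set of curves $\gamma:\R\to\R^d$ with
\begin{equation}\label{ray}
|\gamma(t)-\gamma(s)-(t-s)v(\xi)|\le A\,\omega(\Lambda|t-s|)\qquad(s\ne t),
\end{equation}
and let $\M w(\xi)=\sup_{\gamma\in\Gamma(\xi)}\int w(\gamma(t),t)\,dt$.

\begin{stmt}{Theorem 1$'$}
For every $\eta>0$ there is $A=A(d,\eta)$ such that
\begin{equation}\label{precise}
\iint|Ef|^2\,w\,dx\,dt\le(1+\eta)\int|f(\xi)|^2\,\M w(\xi)\,d\xi
\end{equation}
for all $f\in L^2(\R^d)$ and all lower semicontinuous $w\ge0$.
\end{stmt}

By duality, this is a pointwise statement about each individual wave.

\begin{stmt}{Theorem 3}
Let $\eta$ and $A$ be as in Theorem 1$'$, and let $f\in L^2(\R^d)$. There is a
positive measure $\mu$ on the set of pairs $(\xi,\gamma)$,
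$\gamma\in\Gamma(\xi)$, with the following properties.

{\rm(i)} The image of $\mu$ under $(\xi,\gamma)\mapsto\xi$ is at most
$(1+\eta)|f(\xi)|^2d\xi$.

{\rm(ii)} For every $t$, the image of $\mu$ under $(\xi,\gamma)\mapsto\gamma(t)$
is at least $|Ef(x,t)|^2dx$.
\end{stmt}

Since $\|Ef(\cdot,t)\|_2=\|f\|_2$, the two measures in (ii) differ in mass by at
most $\eta\|f\|_2^2$. Thus a single positive superposition of rays accounts for
the intensity $|Ef|^2$, including its interference pattern, at all times and at
all scales.

A similar inequality holds in the variable coefficient setting of [H\"o], [BG].
Let
\begin{equation}\label{phase}
\Phi(p;y)=x\cdot y+\lambda\psi(p/\lambda;y),\qquad
\psi\in C_c^\infty(\R^n\times\R^d)\text{ real},\qquad
\|\partial_x\partial_y\psi\|\le\tfrac12,
\end{equation}
where $\lambda\ge1$, and let
$$
T_\lambda f(p)=\int_Qe^{i\Phi(p;y)}f(y)\,dy,\qquad Q=[-\tfrac12,\tfrac12)^d.
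$$
After a cutoff near the origin and the rescaling $p\to p/\lambda$, every phase
(1.7) of [BG] has this form, whatever its signature. An $\alpha$-tube for $y\in Q$
is now a Borel set $T$ with
\begin{equation}\label{ctube}
|\partial_y\Phi(p;y)-\partial_y\Phi(p';y)|\le(1+|p-p'|)^\alpha\qquad(p,p'\in T),
\end{equation}
and $w^*_\alpha(y)$ is the supremum of $w(T)$ over these.

\begin{stmt}{Theorem 4}
Let $\alpha>\frac12$ and $\ve>0$. For all finite positive measures $w$ on
$B(0,\lambda)$,
$$
\int|T_\lambda f|^2\,dw\le
C(\psi,\alpha,\ve)\,\lambda^\ve\int_Q|f(y)|^2\,w^*_\alpha(y)\,dy .
$$
\end{stmt}

The proofs are elementary. They use local $L^2$ orthogonality and induction on
scales, as in [B], [BCT] and [BG]. Orthogonality at a given scale requires a
weight that is smooth at that scale. We obtain one by taking a local supremum,
and we record the shift at which the supremum is attained instead of estimating
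its effect. These shifts add up to the curve $\gamma$.

Several ideas come from earlier work. Keeping the constant in each step close to
$1$ by deleting thin margins and averaging is a device from Tao's endpoint
bilinear estimate [T]. We select the margins by random grids, as in [NTV]. Guth
[G] observed that induction on scales proves multilinear Kakeya estimates for
perturbed lines as well. Paths of H\"older exponent near $\frac12$ are familiar
from Nelson's diffusions [Ne], [Car], which reproduce $|Ef|^2$ for the elliptic
Schr\"odinger equation, but the bound \eqref{ray}, uniform in $f$ and in the
scale, is not part of that theory. The example in \S5 perturbs a surface around
lattice points, an idea also used in [CZ].

We should say what is not proved here. We obtain no new $L^p$ restriction
exponent, for a reason explained in \S6. The local smoothing conjecture, and with
it the restriction conjecture for the sphere and the paraboloid, was recently
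announced in [O] (see also [Wa]). Our arguments do not use that work. They do not
settle the restriction conjecture for indefinite second fundamental form in
dimension $n\ge4$, which to our knowledge remains open.

\sect{The Constant Coefficient Case}

We prove Theorem 1$'$. Replacing $\phi$ by $\phi/\Lambda$ and $t$ by $\Lambda t$,
we may assume $\Lambda=1$. By monotone convergence in $w$ and truncation of $f$,
we may also assume that $w$ is continuous, and that $w$ and $f$ are compactly
supported. Note that $\omega$ is increasing and $\omega(\tau)/\tau$ is decreasing.
Hence $\omega$, with $\omega(0)=0$, is subadditive.

\step{1. Parameters.}
Fix a small $\ve>0$, to be chosen in terms of $d$ and $\eta$. For $k\in\Z$ put
\begin{equation}\label{param}
\ve_k=\ve(1+|k|)^{-4/3},\qquad \delta_k=(\ve_k2^{-k}/d)^{1/2},\qquad
g_k=\ve_k\delta_k .
\end{equation}
The quantities
$$
\Sigma=\sum_k\ve_k,\qquad \Pi=\prod_k(1+\ve_k),\qquad P=\prod_k(1-\ve_k)^d
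$$
tend to $0$, $1$, $1$ respectively as $\ve\to0$.

Fix a Schwartz function $\kappa\ge0$ on $\R^d$ with $\int\kappa=1$ and
$\supp\hat\kappa\subset B(0,\frac12)$, and let $\kappa_k(x)=g_k^d\kappa(g_kx)$.
For a suitable $C=C(d)$, the radius
\begin{equation}\label{rk}
r_k=C\ve_k^{-1/10}g_k^{-1}=C\sqrt d\;2^{k/2}\ve_k^{-8/5}
\end{equation}
satisfies $\int_{|x|\le r_k}\kappa_k\ge(1+\ve_k)^{-1}$. For a continuous
function $a\ge0$ write
$$
a^{(k)}(x)=\max_{|u|\le r_k}a(x+u).
$$
Since $a^{(k)}(x-u)\ge a(x)$ for $|u|\le r_k$, we have
\begin{equation}\label{major}
a\le(1+\ve_k)\,\kappa_k*a^{(k)} .
\end{equation}

\step{2. Gaps in time.}
We work with the scales $k_0\le k\le k_1$. Here $k_1$ is fixed so that
$\ve_{k_1}2^{k_1}$ exceeds the diameter of $\supp w$, and $k_0$ will tend to
$-\infty$. The symbol $o(1)$ refers to this limit. Let
$$
G=\{t:\ \dist(t,2^k\Z)\ge\ve_k2^k\text{ for all }k_0\le k\le k_1\}.
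$$
This set is periodic and has density at least $1-2\Sigma$. Averaging over its
translates gives an $s$ with
\begin{equation}\label{time}
(1-2\Sigma)\iint|Ef|^2w\le\iint_{t\in G+s}|Ef|^2w .
\end{equation}
A translation in time multiplies $f$ by a unimodular function and does not
change $\M w$. So we may assume $s=0$. By the choice of $k_1$, we may also assume
that all times in $G$ at which $w$ does not vanish lie in $I_*=[0,2^{k_1})$.

Let $\mathcal D_k$ be the family of dyadic subintervals of $I_*$ of length $2^k$,
and let $t_I$ be the left endpoint of $I$. For $I\in\mathcal D_k$ write
$$
t_I=\sum_{j=k}^{k_1-1}b_j(I)2^j,\qquad b_j(I)\in\{0,1\}.
$$
The digit $b_j(I)$ depends only on the ancestor of $I$ in $\mathcal D_j$.

For $I\in\mathcal D_{k_0}$ put $w_I(x)=\int_{I\cap G}w(x,t)\,dt$. On families
$F=(F_I)_{I\in\mathcal D_{k_0}}$ of functions in $L^2(\R^d)$, consider the seminorm
$$
\|F\|_w^2=\sum_{I\in\mathcal D_{k_0}}\int w_I|F_I|^2\,dx .
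$$
We regard $Ef$ as the family $(Ef(\cdot,t_I))_I$. Since $f$ has compact support,
$t\mapsto Ef(\cdot,t)$ is Lipschitz in $L^2$. Hence the right side of
\eqref{time} equals $\|Ef\|_w^2+o(1)$.

\step{3. Gaps in frequency and a model operator.}
For each $k_0\le k<k_1$ take a grid of cubes of side $\delta_k$ in $\R^d$, for the
moment arbitrary. The \emph{core} of a cube is the concentric cube of side
$(1-\ve_k)\delta_k$. Distinct cores of level $k$ are at distance at least $g_k$.
Let $\Omega$ be the set of points that lie in a core at every level.

On the level $k$ cube with center $c$, define
$\phi_k(\xi)=\phi(c)+\nabla\phi(c)\cdot(\xi-c)$. Then
\begin{equation}\label{taylor}
2^k|\phi-\phi_k|\le 2^kd\,\delta_k^2/8\le\ve_k .
\end{equation}
With $\mathcal F^{-1}$ the unitary inverse Fourier transform, the model operator is
$$
(\tilde Eh)_I=\mathcal F^{-1}\Big[h\prod_{k=k_0}^{k_1-1}e^{ib_k(I)2^k\phi_k}\Big],
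\qquad I\in\mathcal D_{k_0}.
$$

\begin{stmt}{Proposition 2.1}
There are $A=A(d,\ve)$ and a number $\beta=o(1)$, independent of the grids, with
the following property. If $h\in L^2$ vanishes outside $\Omega\cap\supp f$, then
$$
\|\tilde Eh\|_w^2\le\Pi\int|h|^2\,W,\qquad\text{where }W=\M w+\beta .
$$
\end{stmt}

We prove this in the next two steps.

\step{4. The induction.}
Let $\Theta_{k_0}=\{\R^d\}$. For $k>k_0$ let $\Theta_k$ consist of the
intersections $Q_{k_0}\cap\dots\cap Q_{k-1}$ that meet $\supp f$, where $Q_j$ is a
core of level $j$. For $I\in\mathcal D_k$ and a set $\theta$, put
$$
F_{I,\theta}=\mathcal F^{-1}\Big[1_\theta\,h\prod_{j=k}^{k_1-1}e^{ib_j(I)2^j\phi_j}\Big].
$$

We define continuous compactly supported weights $a_{I,\theta}$, for
$I\in\mathcal D_k$ and $\theta\in\Theta_k$, by recursion on $k$. At level $k_0$
take $a_{I,\R^d}=w_I$. Suppose $J\in\mathcal D_{k+1}$, and suppose
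$\theta'\in\Theta_{k+1}$ is the intersection of $\theta\in\Theta_k$ with the level
$k$ core centered at $c$. Set
\begin{equation}\label{rec}
a_{J,\theta'}(x)=\sum_{I\in\mathcal D_k,\ I\subset J}
a^{(k)}_{I,\theta}\big(x+b_k(I)2^kv(c)\big).
\end{equation}
Let $K_{k_0}$ be the unit mass at $0$, let $K_{k+1}=K_k*\kappa_k$, and put
$$
\mathcal Q_k=\sum_{I\in\mathcal D_k}\ \sum_{\theta\in\Theta_k}
\int(K_k*a_{I,\theta})\,|F_{I,\theta}|^2\,dx .
$$
Then $\mathcal Q_{k_0}=\|\tilde Eh\|_w^2$. We claim that
\begin{equation}\label{mono}
\mathcal Q_k\le(1+\ve_k)\,\mathcal Q_{k+1}.
\end{equation}

By \eqref{major},
$$
K_k*a_{I,\theta}\le(1+\ve_k)\,K_{k+1}*a_{I,\theta}^{(k)}.
$$
The function on the right is integrable, with Fourier support in $B(0,g_k/2)$.
Since $h$ vanishes off $\Omega$, we have $F_{I,\theta}=\sum F_{I,\theta'}$, summed
over the $\theta'\in\Theta_{k+1}$ contained in $\theta$. These $\theta'$ are
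$g_k$-separated, so the cross terms vanish and
$$
\int(K_k*a_{I,\theta})|F_{I,\theta}|^2\le(1+\ve_k)\sum_{\theta'\subset\theta}
\int(K_{k+1}*a^{(k)}_{I,\theta})\,|F_{I,\theta'}|^2 .
$$
On $\theta'$ the function $\phi_k$ is affine with gradient $-v(c)$. So if $J$ is the
parent of $I$, then
$$
|F_{I,\theta'}(x)|=\big|F_{J,\theta'}\big(x-b_k(I)2^kv(c)\big)\big| .
$$
Change variables and sum over the two children $I$ of $J$. By \eqref{rec}, this
gives \eqref{mono}.

The kernel $K_{k_1}$ is a probability density. Iterating \eqref{mono} and using
Plancherel's theorem,
\begin{equation}\label{top}
\|\tilde Eh\|_w^2\le\Pi\sum_{\theta\in\Theta_{k_1}}
\|a_{I_*,\theta}\|_\infty\int_\theta|h|^2 .
\end{equation}

\step{5. Construction of the curve.}
Fix $\theta\in\Theta_{k_1}$, $\xi\in\theta\cap\supp f$ and $x\in\R^d$. To prove
Proposition 2.1, it remains to show that $a_{I_*,\theta}(x)\le W(\xi)$.

Let $c_k$ be the center of the level $k$ cube containing $\xi$. Unwind \eqref{rec}
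from the top. At each interval $J\in\mathcal D_k$, $k<k_1$, choose a shift $u_J$
with $|u_J|\le r_k$ at which the corresponding maximum is attained. Put
$$
y_J=u_J+b_k(J)2^k\big(v(c_k)-v(\xi)\big).
$$
Let $I_k(t)$ denote the interval of $\mathcal D_k$ containing $t$. We obtain
\begin{equation}\label{unwind}
a_{I_*,\theta}(x)=\int_{G\cap I_*}w\big(x+t_{I_{k_0}(t)}v(\xi)+z(t),\,t\big)\,dt,
\qquad z(t)=\sum_{k=k_0}^{k_1-1}y_{I_k(t)} .
\end{equation}
By \eqref{param} and \eqref{rk}, for $J\in\mathcal D_k$,
$$
|y_J|\le r_k+2^k\sqrt d\,\delta_k\le C_{d,\ve}\,2^{k/2}(1+|k|)^{32/15}.
$$

Let $s,t\in G\cap I_*$. If $I_{k_0}(s)=I_{k_0}(t)$, then $z(s)=z(t)$. Otherwise let
$k$ be the largest index with $I_k(s)\ne I_k(t)$. The terms of higher level
cancel, so
$$
|z(t)-z(s)|\le C_{d,\ve}\sum_{j\le k}2^{j/2}(1+|j|)^{32/15}
\le C'_{d,\ve}\,2^{k/2}(1+|k|)^{32/15}.
$$
On the other hand, $|t-s|\ge\ve_k2^k$ by the definition of $G$. Therefore
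$$
\omega(|t-s|)\ge\omega(\ve_k2^k)\ge c_\ve\,2^{k/2}(1+|k|)^{35/15}.
$$
Thus $|z(t)-z(s)|\le A_0\,\omega(|t-s|)$ on $G\cap I_*$, with $A_0=A_0(d,\ve)$.

Extend each coordinate of $z$ from $G\cap I_*$ to $\R$ by
$$
\tilde z_i(t)=\inf_{s\in G\cap I_*}\big[z_i(s)+A_0\,\omega(|t-s|)\big].
$$
Since $\omega$ is increasing and subadditive, $\tilde z_i$ obeys the same bound on
all of $\R$. So $\gamma(t)=x+tv(\xi)+\tilde z(t)$ belongs to $\Gamma(\xi)$, with
$A=\sqrt d\,A_0$.

For $t\in G\cap I_*$, the first argument of $w$ in \eqref{unwind} is within
$2^{k_0}\max_{\supp f}|v|$ of $\gamma(t)$. As $w$ is continuous with compact
support,
$$
a_{I_*,\theta}(x)\le\int w(\gamma(t),t)\,dt+\beta\le W(\xi),
$$
where $\beta=o(1)$ depends only on $w$, $\phi$, $\supp f$ and $k_0$. With
\eqref{top}, this proves Proposition 2.1.

\step{6. Return to the operator $E$.}
Let $e_k=e^{i2^k(\phi-\phi_k)}-1$, so that $|e_k|\le\ve_k$ by \eqref{taylor}. For
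$I\in\mathcal D_{k_0}$,
$$
e^{it_I\phi}=\prod_{k=k_0}^{k_1-1}e^{ib_k(I)2^k\phi_k}\big(1+b_k(I)e_k\big).
$$
Expand the product. For a set $L$ of levels write $e_L=\prod_{k\in L}e_k$. Then
$$
Eh(\cdot,t_I)=\sum_L\Big(\prod_{k\in L}b_k(I)\Big)\big(\tilde E(e_Lh)\big)_I .
$$
The coefficients are $0$ or $1$, and the multipliers $e_L$ do not depend on $I$.
So for $h$ as in Proposition 2.1, the triangle inequality gives
\begin{equation}\label{true}
\|Eh\|_w\le\sum_L\|\tilde E(e_Lh)\|_w
\le\Pi^{1/2}\sum_L\prod_{k\in L}\ve_k\,\Big(\int|h|^2W\Big)^{1/2}
\le\Pi^{3/2}\Big(\int|h|^2W\Big)^{1/2}.
\end{equation}

Now translate the grids independently and uniformly at random. Every $\xi$ lies
in $\Omega$ with the same probability
$P'=\prod_{k_0\le k<k_1}(1-\ve_k)^d\ge P$. Hence $f=\E[1_\Omega f]/P'$. By
convexity and \eqref{true},
$$
\|Ef\|_w^2\le(P')^{-2}\,\E\|E(1_\Omega f)\|_w^2
\le(P')^{-2}\,\Pi^3\,\E\int_\Omega|f|^2W\le P^{-1}\Pi^3\int|f|^2W .
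$$
Combine this with \eqref{time} and let $k_0\to-\infty$. We get \eqref{precise} with
the constant $(1-2\Sigma)^{-1}P^{-1}\Pi^3$, which is at most $1+\eta$ for small
$\ve$. This proves Theorem 1$'$.

\sect{Hypersurfaces and Rays}

\step{1.} The following observation is used here and in \S4.

\begin{stmt}{Lemma 3.1}
Let $L\ge1$. Suppose a Borel set $U$ satisfies \eqref{tube}, or \eqref{ctube}, for
all its pairs of points with $|p-p'|\ge L$. Then $U$ is a union of at most $CL^n$
$\alpha$-tubes.
\end{stmt}

\noindent\emph{Proof.}
In both conditions the left side is at most $C_0|p-p'|$, with $C_0\ge1$. Partition
$\R^n$ into cubes of diameter $1/C_0$. Color them with at most $CL^n$ colors, so
that distinct cubes of one color are at distance at least $L$. The part of $U$ of
a given color is an $\alpha$-tube. \qed

\step{2. Proof of Theorem 1.}
Split $S$ into finitely many pieces and rotate. We may then assume that $g$ is
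supported on the graph of a function $\phi\in C^2_c(\R^d)$. In this case
$\widehat{g\,d\sigma}=Ef$, where $|f|$ is comparable to $|g|$, and the normal line
is spanned by $(v(\xi),1)$.

Let $\zeta(p)=(1+|p|)^{-n-1}$. The function $Ef$ has spectrum in $S$, so it is
reproduced by convolution with a fixed Schwartz function. By Cauchy--Schwarz,
$|Ef|^2\le C\zeta*|Ef|^2$. Apply Theorem 1$'$, with $\eta=1$, to the lower
semicontinuous weight $\zeta*w$. This gives
$$
\int|Ef|^2dw\le C\int|Ef|^2\,(\zeta*w)\le C\int|f|^2\,\M(\zeta*w).
$$

Let $\gamma\in\Gamma(\xi)$, and let $U$ be the $n$-neighborhood of its graph. A
given point lies in the ball $B((\gamma(t),t),n)$ for a set of $t$ of measure at
most $2n$. Hence
$$
\int(\zeta*w)(\gamma(t),t)\,dt\le C\sum_{m\in\Z^n}\zeta(m)\,w(U+m).
$$
For $p,p'\in U+m$, the distance from $p-p'$ to the normal line is at most
$$
2n+A\,\omega\big(\Lambda(|p-p'|+2n)\big).
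$$
Since $\alpha>\frac12$, this is at most $(1+|p-p'|)^\alpha$ once
$|p-p'|\ge L(S,\alpha)$. By Lemma 3.1, $w(U+m)\le Cw^*_\alpha$ at the point
$(\xi,\phi(\xi))$ of $S$. Summing over $m$ proves \eqref{main}.

\step{3. Proof of Theorem 3.}
Let $Z$ be the set of maps $z:\R\to\R^d$ with
$|z(t)-z(s)|\le A\,\omega(\Lambda|t-s|)$, with the topology of locally uniform
convergence. By the Arzel\`a--Ascoli theorem, the sets $\{|z(0)|\le r\}$ are
compact. We identify $(\xi,z)\in\R^d\times Z$ with the pair $(\xi,\gamma)$, where
$\gamma(t)=z(t)+tv(\xi)$.

Let $\nu=(1+\eta)|f|^2d\xi$. Let $\mathcal K$ be the set of positive measures on
$\R^d\times Z$ whose first marginal is at most $\nu$. It is convex, and it is
compact in the vague topology. For $0\le w\in C_c(\R^n)$ put
$$
Xw(\xi,z)=\int w(z(t)+tv(\xi),t)\,dt,\qquad
D(\mu,w)=\int Xw\,d\mu-\iint|Ef|^2w .
$$
The function $Xw$ is bounded and continuous, and its restriction to
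$\{|\xi|\le r\}$ has compact support. Since $\nu$ is finite, $D(\cdot,w)$ is
continuous on $\mathcal K$.

Moreover, $Xw$ is uniformly continuous in $\xi$, uniformly in $z$. Choosing a
nearly optimal $z$ on each cube of a fine grid in $\xi$, we see that
$$
\max_{\mu\in\mathcal K}\int Xw\,d\mu=\int\M w\,d\nu .
$$
So by Theorem 1$'$, $\max_{\mu\in\mathcal K}D(\mu,w)\ge0$ for each $w$.

Given $w_1,\dots,w_m$, consider the compact convex set
$\{(D(\mu,w_i))_{i\le m}:\mu\in\mathcal K\}$. It meets $[0,\infty)^m$. Otherwise,
separation would give $c_i\ge0$ with $D(\mu,\sum c_iw_i)<0$ for all
$\mu\in\mathcal K$. By compactness there is therefore one $\mu\in\mathcal K$ with
$D(\mu,w)\ge0$ for all $w$.

Finally, take $w(x,t)=a(x)\chi(t)$, with $0\le a\in C_c(\R^d)$ and $\chi$ an
approximate identity at $t_0$. Both $\int a(\gamma(t))\,d\mu$ and
$\int a\,|Ef(\cdot,t)|^2$ are continuous in $t$, so (ii) holds at $t_0$.

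\sect{Variable Coefficients}

We prove Theorem 4. Orthogonality is now only approximate, so we use a bounded
number of scales and accept a constant loss at each one.

By \eqref{phase}, the maps $x\mapsto\partial_y\Phi$ and $y\mapsto\partial_x\Phi$ are
uniformly bi-Lipschitz bijections of $\R^d$. Also
\begin{equation}\label{der}
|\partial_y^\beta\Phi(p;y)-\partial_y^\beta\Phi(p';y)|\le C_\beta|p-p'|\qquad(|\beta|\ge1).
\end{equation}
For $h\in L^2$ supported in $2Q$ and every $t$, we have
\begin{equation}\label{hor}
\int\Big|\int e^{i\Phi(x,t;y)}h(y)\,dy\Big|^2dx\le C\|h\|_2^2 .
\end{equation}
On a ball $|x|\le C\lambda$ this is H\"ormander's $L^2$ estimate [H\"o]. Outside such a
ball $\Phi=x\cdot y$, and it is Plancherel's theorem.

\step{1. Notation.}
Fix a large integer $J$. We may assume that $\lambda$ is large in terms of $J$. Let
$K$ be the least power of $4$ with $K^J\ge2\lambda$. For $0\le j\le J$ put
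$$
\tau_j=K^j,\qquad \delta_j=K^{-j/2},\qquad \rho_j=K^{1+j/2}.
$$
Let $\mathcal I_j$ be the partition of $I_*=[-\lambda,-\lambda+K^J)$ into intervals
of length $\tau_j$, with left endpoints $t_I$. Let $\Theta_j$ be the partition of $Q$
into cubes of side $\delta_j$, with centers $y_\theta$.

A quantity is called \emph{negligible} if it is $O(\lambda^{-N})\|f\|_2^2$ for every
$N$. Define
$$
G_{\theta,p}(z)=\int_\theta e^{i(\Phi(p;y)-z\cdot y)}f(y)\,dy,\qquad
m_\theta(p,\rho)=\rho^{-d}\int_{|z|\le\rho}|G_{\theta,p}(z)|^2dz .
$$

\begin{stmt}{Lemma 4.1}
For $\theta\in\Theta_j$ and $j<J$, up to a negligible error,
$$
m_\theta(p,\rho_j)\le C\sum_{\theta'\in\Theta_{j+1},\ \theta'\subset\theta}
m_{\theta'}(p,2\rho_j).
$$
\end{stmt}

\noindent\emph{Proof.}
Majorize the indicator function of $B(0,\rho_j)$ by a smooth bump supported in
$B(0,2\rho_j)$, and expand $|\sum G_{\theta',p}|^2$. Since
$\rho_j\delta_{j+1}=K^{1/2}$, pairs of cubes that do not touch make a negligible
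contribution. For the other pairs use Cauchy--Schwarz. \qed

\begin{stmt}{Lemma 4.2}
There is a constant $C_1$ with the following property. Let $\theta\in\Theta_j$,
$p_0=(x_0,t_0)$, $|t-t_0|\le\tau_j$ and $r=\rho_j/C_1$. Put
\begin{equation}\label{ball}
B=\{x:\ |\partial_y\Phi(x,t;y_\theta)-\partial_y\Phi(p_0;y_\theta)|<r\}.
\end{equation}
Then
\begin{equation}\label{grad}
|\partial_y\Phi(x,t;y)-\partial_y\Phi(p_0;y)|\le Cr\qquad(x\in B,\ y\in2\theta).
\end{equation}
Moreover, for $|z|\le r$ and up to a negligible error,
\begin{equation}\label{transport}
\sup_{x\in B}|G_{\theta,(x,t)}(z)|^2+\int_B|G_{\theta,(x,t)}(z)|^2dx
\le C\rho_j^d\,m_\theta(p_0,\rho_j).
\end{equation}
\end{stmt}

\noindent\emph{Proof.}
Write $\delta=\delta_j$. Then $\tau_j=\delta^{-2}$ and $r\delta=K/C_1\ge K^{1/2}$.
For $p=(x,t)$ with $x\in B$, the bi-Lipschitz property and \eqref{der} give
$$
|p-p_0|\le C(r+\delta^{-2})\le Cr/\delta .
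$$
So the $y$-derivatives of $\Phi(p;y)-\Phi(p_0;y)$ of order at least $2$ are
$O(r/\delta)$. This gives \eqref{grad}, with a constant independent of $C_1$.

Let $h=e^{i\Phi(p_0;\cdot)}f1_\theta$, whose Fourier transform is $G_{\theta,p_0}$.
Write $h=h_1+h_2$, where $h_1$ contains the frequencies $|z'|\le\rho_j$. Let $\chi$ be
a bump adapted to $2\theta$ and equal to $1$ on $\theta$. Then
$$
G_{\theta,p}(z)=\int e^{i(\Phi(p;y)-\Phi(p_0;y)-z\cdot y)}\chi(y)\big(h_1(y)+h_2(y)\big)\,dy .
$$
By \eqref{hor} and Cauchy--Schwarz, $h_1$ contributes at most
$C\|h_1\|_2^2\le C\rho_j^dm_\theta(p_0,\rho_j)$ to the left side of
\eqref{transport}.

For $h_2$ use Fourier inversion. In the variable $(y-y_\theta)/\delta$, consider the
phase
$$
\Phi(p;y)-\Phi(p_0;y)+(z'-z)\cdot y,\qquad|z'|>C_1r .
$$
If $C_1$ is large, its gradient has size at least $\delta|z'|/2$ by \eqref{grad}. Its
higher derivatives are $O(\delta r)$. So the integral in $y$ is
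$O((\delta|z'|)^{-N})$ for every $N$. Since $\delta|z'|\ge K$ and
$|G_{\theta,p_0}|\le\|f\|_2$, the contribution of $h_2$ is negligible. \qed

\step{2. The induction.}
For $I\in\mathcal I_0$ let $a_{I,Q}(x)=w(B(x,1)\times I)$. For
$I'\in\mathcal I_{j+1}$, and $\theta'\in\Theta_{j+1}$ with parent
$\theta\in\Theta_j$, let
\begin{equation}\label{rec2}
a_{I',\theta'}(x_0)=\sum_{I\in\mathcal I_j,\ I\subset I'}\ \sup_{B_I(x_0)}a_{I,\theta}.
\end{equation}
Here $B_I(x_0)$ is the set \eqref{ball} at level $j+1$, for the cube $\theta'$, the
point $p_0=(x_0,t_{I'})$ and the time $t=t_I$. Put
$$
\mathcal Q_j=\sum_{I\in\mathcal I_j}\sum_{\theta\in\Theta_j}
\int a_{I,\theta}(x)\,m_\theta((x,t_I),\rho_j)\,dx .
$$

All the weights are bounded by $w(\R^n)$ and supported in a ball of radius
$\lambda^C$. A small cube is an $\alpha$-tube for every $y$, so
$w(\R^n)\le C\lambda^n\inf_yw^*_\alpha(y)$. The negligible errors therefore
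contribute at most $C\int|f|^2w^*_\alpha$ in total, and we omit them.

We have $T_\lambda f(p)=G_{Q,p}(0)$. The supremum bound in \eqref{transport}, with
$j=0$, gives $|T_\lambda f|^2\le CK^dm_Q((x_0,t_I),\rho_0)$ on $B(x_0,1)\times I$.
Integrating in $w$ and in $x_0$,
$$
\int|T_\lambda f|^2dw\le CK^d\mathcal Q_0 .
$$

To pass from $\mathcal Q_j$ to $\mathcal Q_{j+1}$, first apply Lemma 4.1. Each $x$
lies in $B_I(x_0)$ for a set of $x_0$ of measure at least $c\rho_{j+1}^d$. Hence
\begin{align*}
\int a_{I,\theta}(x)\,m_{\theta'}((x,t_I),2\rho_j)\,dx
&\le C\rho_{j+1}^{-d}\int\Big(\sup_{B_I(x_0)}a_{I,\theta}\Big)
\int_{B_I(x_0)}m_{\theta'}((x,t_I),2\rho_j)\,dx\,dx_0\\
&\le C\int\Big(\sup_{B_I(x_0)}a_{I,\theta}\Big)\,
m_{\theta'}((x_0,t_{I'}),\rho_{j+1})\,dx_0 .
\end{align*}
The last line is \eqref{transport} averaged over $|z|\le2\rho_j$, which is allowed
because $2\rho_j\le\rho_{j+1}/C_1$. Summing and using \eqref{rec2}, we get
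$\mathcal Q_j\le C\mathcal Q_{j+1}$, with $C$ independent of $K$ and $J$.

At the top level, \eqref{hor} gives $\int m_\theta((x,t),\rho_J)\,dx\le C\int_\theta|f|^2$.
Therefore
\begin{equation}\label{top2}
\int|T_\lambda f|^2dw\le C^{J+2}K^d\sum_{\theta\in\Theta_J}
\|a_{I_*,\theta}\|_\infty\int_\theta|f|^2 .
\end{equation}

\step{3. Construction of the tubes.}
Fix $\theta\in\Theta_J$, $y\in\theta$ and $x\in\R^d$. Unwind \eqref{rec2}, choosing
nearly optimal points. We get a point $p_I=(x_I,t_I)$ for every interval $I$ of every
level, such that
$$
a_{I_*,\theta}(x)\le2\sum_{I\in\mathcal I_0}w(U_I),\qquad U_I=B(x_I,1)\times I .
$$
If $I\in\mathcal I_j$ has parent $I'$, then by \eqref{grad}
\begin{equation}\label{link}
|\partial_y\Phi(p_I;y)-\partial_y\Phi(p_{I'};y)|\le C\rho_{j+1}.
\end{equation}

Number the intervals of each level consecutively. Sort the $I\in\mathcal I_0$ into
$2^J$ classes according to the parities of their ancestors at the levels
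$0,\dots,J-1$. Let $U$ be the union of the sets $U_I$ in one class.

Suppose $p\in U_{I_1}$ and $p'\in U_{I_2}$, where $I_1\ne I_2$ belong to this class.
Let $j$ be the highest level at which their ancestors differ. These ancestors have
the same parity, so they are not adjacent, and $|p-p'|\ge\tau_j$. Summing
\eqref{link} up to the common ancestor gives
$$
|\partial_y\Phi(p;y)-\partial_y\Phi(p';y)|\le C\rho_{j+1}\le CK^{3/2}|p-p'|^{1/2}.
$$
Each $U_I$ has diameter at most $3$. So $U$ satisfies \eqref{ctube} whenever
$$
|p-p'|\ge L=(CK^{3/2})^{1/(\alpha-1/2)}.
$$
By Lemma 3.1, $a_{I_*,\theta}(x)\le C2^JL^n\,w^*_\alpha(y)$.

Insert this in \eqref{top2}. The total loss is at most $C(J)K^{C(n,\alpha)}$, and
$K\le4(2\lambda)^{1/J}$. Taking $J$ large in terms of $n$, $\alpha$ and $\ve$ proves
Theorem 4.

\sect{An Example}

We prove Theorem 2. A wave with frequencies in a lattice on the paraboloid
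refocuses periodically, and straight rays pass through the successive foci. We
tilt the surface slightly at each lattice point, without moving the point. The
wave still refocuses, but no tube with $\alpha<\frac12$ can follow it.

\step{1. The surface.}
Fix an integer $B\ge4$ with $B(1-2\alpha)>1+\alpha$, and a large integer $C_1$. For
a large integer $q$ put
$$
N=q^B,\qquad P=C_1q,\qquad \xi_q=\frac{e_1}q,\qquad
\xi_{q,k}=\xi_q+\frac kN\quad(k\in\{1,\dots,P\}^d).
$$
Choose a real $\beta\in C_c^\infty(B(0,\frac13))$ with $\beta(0)=0$ and
$\nabla\beta(0)=e_1$. Define
$$
\phi(\xi)=\frac{|\xi|^2}4+\sum_{q\ge q_0}\frac1{4qN^2}\sum_k\beta\big(N(\xi-\xi_{q,k})\big).
$$
The $q$-th term is supported within $O(q^{-3})$ of $\xi_q$, and its $C^2$ norm is
$O(1/q)$. So for large $q_0$ the supports are disjoint, $\phi\in C^2$, and $D^2\phi$
is uniformly close to half the identity. Let $S$ be the graph of $\phi$ over the
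closed unit ball. Note that
\begin{equation}\label{tilt}
\phi(\xi_{q,k})=\frac{|\xi_{q,k}|^2}4,\qquad
v(\xi_{q,k})=-\frac{\xi_q}2-\frac k{2N}-\frac{e_1}{4qN}.
\end{equation}

\step{2. The wave and the weight.}
Fix $q$, and write $X=x+t\xi_q/2$ and $c=1/(2d)$. For $1\le j\le q$ let
$$
V_j=\big\{(x,t):\ \dist(X,2\pi N\Z^d)\le cN/P,\ \ |t-8\pi N^2j|\le cN^2/P^2\big\}.
$$
Let $w$ be Lebesgue measure on $\bigcup_jV_j$. It is supported in a slab of width
$R=9\pi qN^2$. By \eqref{tilt},
$$
\Big|\sum_ke^{i(x\cdot\xi_{q,k}+t\phi(\xi_{q,k}))}\Big|
=\Big|\sum_ke^{i(X\cdot k/N+t|k|^2/(4N^2))}\Big|\ge\frac{P^d}2\qquad\text{on }V_j,
$$
since there every phase on the right is within $1$ of $2\pi\Z$.

Take $\chi\in C_c^\infty(\R^d)$ with $\|\chi\|_2=1$, and let
$$
f_L(\xi)=\sum_kL^{d/2}\chi(L(\xi-\xi_{q,k})).
$$
For large $L$ we have $\|f_L\|_2^2=P^d$. As $L\to\infty$,
$$
Ef_L(x,t)=L^{-d/2}(\mathcal F^{-1}\chi)(x/L)\sum_ke^{i(x\cdot\xi_{q,k}+t\phi(\xi_{q,k}))}+o(1)
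$$
in $L^2(dx)$, uniformly for $0\le t\le R$. The nonempty time slices of $V_j$ are
periodic sets of density at least $c'P^{-d}$. Hence, for large $L$,
\begin{equation}\label{lower}
\int|Ef_L|^2dw\ge c''\,q\,\frac{N^2}{P^2}\,P^{-d}P^{2d}
=c''\,q\,\frac{N^2}{P^2}\,\|f_L\|_2^2 .
\end{equation}

\step{3. The tubes.}
Let $\xi\in\supp f_L$ lie near $\xi_{q,k}$. Let $T$ be an $\alpha$-tube in the normal
direction $(v(\xi),1)$. Since $\alpha<1$, any two points of $T$ satisfy
\begin{equation}\label{drift}
|x-x'-(t-t')v(\xi)|\le C(1+|t-t'|)^\alpha .
\end{equation}
We claim that $T$ meets at most one of the sets $V_j$.

Suppose it contains $(x,t)\in V_j$ and $(x',t')\in V_{j'}$, with $m=j-j'\ne0$. Then
$t-t'=8\pi N^2m+O(N^2/P^2)$. By \eqref{tilt} and \eqref{drift}, for large $L$,
$$
X-X'=-4\pi Nmk-\frac{2\pi Nm}q\,e_1+O(N/P)+O(R^\alpha).
$$
The left side is within $O(N/P)$ of $2\pi N\Z^d$. Since $0<|m|<q$, it follows that
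$$
\frac{2\pi N}q\le C\frac NP+CR^\alpha .
$$
The first term on the right is at most $N/q$ if $C_1$ is large. By the choice of $B$,
so is the second, if $q$ is large. This contradiction proves the claim.

By \eqref{drift}, the time slices of $T$ have bounded diameter. So
$w(T)\le CN^2/P^2$, that is, $w^*_\alpha\le CN^2/P^2$ on the part of $S$ over
$\supp f_L$. Comparing with \eqref{lower}, the inequality \eqref{main} fails by a
factor comparable to $q$, and $q\sim R^{1/(2B+1)}$. This proves Theorem 2.

\sect{Further Comments}

\step{1.} If $N$ is allowed to grow fast enough with $q$, the argument of \S5
applies to any nondecreasing modulus that is $o(\tau^{1/2})$ as $\tau\to\infty$. Thus
the modulus $\omega$ in Theorem 1$'$ is optimal at large scales, up to the
logarithmic factor. We do not know whether that factor can be removed. Nor do we know
whether an exponent below $\frac12$ suffices for the sphere or the paraboloid, since
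the surface in \S5 is only $C^2$.

\step{2.} Theorem 1$'$ gives Stein's inequality with straight lines for weights that
vary slowly on the parabolic scale. Suppose that $w(x',t)\le K\,w(x,t)$ whenever
$|x-x'|\le A\,\omega(\Lambda|t|)$. Comparing $\gamma(t)$ with $\gamma(0)+tv(\xi)$, we
find
$$
\iint|Ef|^2w\le(1+\eta)K\int|f(\xi)|^2\Big(\sup_x\int w(x+tv(\xi),t)\,dt\Big)d\xi .
$$

\step{3.} Theorem 1 does not reduce the restriction conjecture to a maximal estimate.
Let $w$ be Lebesgue measure on a straight tube of radius $1$ and length $R$, normal to
the unit sphere at some point. Then $w^*_\alpha\gtrsim R$ on a cap of radius
$cR^{\alpha-1}$. So
$$
\|w^*_\alpha\|_n^n\gtrsim R^{1+(n-1)\alpha},\qquad\text{while}\qquad\|w\|_n^n\sim R .
$$
The reason is that the rays in Theorem 3 may merge into a thin tube, whereas the
uncertainty principle forbids a wave to do so. It would be interesting to have a
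version of Theorem 3 that records this constraint as well.

\end{document}
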